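\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pow}{Pow}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\spn}{span}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Best Attainable Size and Power of\\ Autocorrelation Robust Tests}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tests on means, trends and breaks can be made robust to autocorrelation only if the error process is restricted. We determine how much power this robustness costs, when size must be controlled uniformly over a nonparametric class of stationary Gaussian errors and \emph{all} tests are allowed to compete. With $m$ series, $n$ observations and a bound $\tau=o(n)$ on persistence, the smallest possible loss of average power relative to the oracle is an explicit multiple of $(\tau/(mn))^{2/3}$. One data-driven test attains this bound at every regular error process. For $m=1$ it follows that the size-power frontier known for kernel estimators is the frontier for all tests. For joint hypotheses this is false. In the location model the true frontier lies lower by the factor $m$, and it is reached by estimating the scale and the shape of the long-run covariance matrix with different bandwidths. When $m$ grows, the difference becomes one of first order. If $m\ll n/\tau\ll m^{5/4}$, the new test has the power of the oracle, while every size-controlled Wald test based on a nonnegative definite quadratic estimator has trivial power under white noise.

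AMS Mathematics Subject Classification 2020: 62F03, 62F05, 62M10, 62M15

Keywords: Size distortion, power envelope, autocorrelation, HAC, long-run variance, bandwidth choice, joint hypotheses
\end{abstract}

\section{Introduction}

Autocorrelation robust tests standardize a least squares estimator by an estimator of the long-run covariance matrix. Since Newey and West (1987) and Andrews (1991), a central question has been how to choose that estimator. Averaging over many frequencies creates bias and makes the test overreject. Averaging over few, with the critical values of Kiefer and Vogelsang (2005), costs power. Higher-order expansions quantify both effects (Velasco and Robinson (2001), Sun, Phillips and Jin (2008), Sun (2014)). Lazarus, Lewis and Stock (2021) combined them into a size-power frontier for Wald tests based on nonnegative definite kernel or series estimators. That frontier is attained by the quadratic spectral kernel.

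This theory compares tests within one family, and its expansions are pointwise in the error process. Preinerstorfer and P\"otscher (2016) showed how much the second limitation matters: the usual tests for a mean have size one as soon as all AR(1) errors are allowed. No other test offers a way out if the spectrum is unrestricted, because a Gaussian random constant added to white noise is a limit of stationary errors and looks exactly like a shift in the mean. Some restriction is therefore needed. In their Subsection 3.2.2 they observe that size can then be controlled by raising the critical value, but that the loss of power may be severe. This raises the question we answer here. Given a bound on persistence, how much power must \emph{any} valid test give up, and which test gives up no more?

In Section \ref{main} we solve this problem, including the constant, for $m$ regression equations with regressors such as an intercept, trends or break dummies. Theorem \ref{envelope} gives the power envelope of all tests whose size over the whole covariance model is at most $\alpha$. It also gives one test that attains the envelope at every regular error process. Theorem \ref{frontier} gives the size-power frontier of all tests.

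For $m=1$ these results show that nothing improves on quadratic spectral weights, be it prewhitening, a bootstrap, a data-driven bandwidth, or a test not yet invented. For $m>1$ the conventional Wald statistic is not optimal, whatever nonnegative definite kernel and bandwidth are used (Theorem \ref{wald}). The reason is that bias in the \emph{scale} of the covariance estimator enters the size linearly, whereas bias in its \emph{shape} enters only quadratically. The two should be estimated with different bandwidths. In Section \ref{many} we let $m$ grow and find a range in which this makes the difference between oracle power and no power.

We next discuss related work. P\"otscher and Preinerstorfer (2018, 2019) characterize when a given robust statistic has a size-controlling critical value, but do not compare it with other tests. M\"uller (2007, 2014) studies optimal procedures based on a fixed number of low-frequency averages, and M\"uller and Watson (2022) give numerical efficiency bounds for spatial data. The closest paper is Dou (2024). For $m=1$ and a Whittle-type approximation of the location model, he derives finite-sample optimal scale-invariant tests under a bound on persistence and evaluates them numerically. Our least favorable spectrum has the same truncated shape as his. We work in the exact Gaussian model, impose no invariance, obtain the bound in closed form, and treat joint hypotheses.

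Matching a two-point lower bound with a bias-corrected linear procedure is an idea from Donoho (1994) and Armstrong and Koles\'ar (2018). Dividing a Wald statistic by an average eigenvalue is the first-order correction of Rao and Scott (1981) in survey sampling; see also Thomas and Rao (1987). We are not aware of its use in autocorrelation robust testing, or of an optimality result for it. A different remedy for the size distortions of joint tests, based on sample splitting, is proposed by Zhang and Shao (2026).

The results of Section \ref{main} rest on two general propositions, which are stated in Section \ref{general}. All proofs are in the appendices.

\section{The Hypothesis Testing Framework}\label{frame}

Consider the model
\[
Y=X\beta+U,
\]
where $X$ is a nonstochastic $n\times k$ matrix of rank $k$ and $\beta$ is $k\times m$. The rows $u_1',\dots,u_n'$ of $U$ come from a zero-mean stationary Gaussian process with
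\[
\E u_{t+j}u_t'=\frac1{2\pi}\int_{-\pi}^{\pi}e^{\iota j\omega}F(\omega)\,d\omega .
\]
We test $R\beta=r$, where $R$ is $p\times k$ of rank $p$. This amounts to $q=mp$ scalar restrictions. The case $m=1$ is the setting of Section 3 in Preinerstorfer and P\"otscher (2016). The case $X=(1,\dots,1)'$, in which $q=m$, is the \emph{location model} used by Sun (2014) and Lazarus, Lewis and Stock (2021).

We write $\|\cdot\|$ for the Euclidean and the operator norm, and $\|\cdot\|_F$ for the Frobenius norm. The long-run covariance matrix $\Omega=F(0)$ is assumed to be positive definite, and we set $\tilde F=\Omega^{-1/2}F\Omega^{-1/2}$. The covariance model $\mathfrak F(\tau,K)$ consists of all $F$ such that, for every $\omega\in[-\pi,\pi]$,
\begin{gather}
m^{-1}\tr\tilde F(\omega)\ge 1-\tau^2\omega^2, \label{curv}\\
\|\operatorname{Re}\tilde F(\omega)-I\|\le K\tau^2\omega^2,\qquad
\|\tilde F(\omega)-I\|\le K\min(\tau|\omega|,1). \label{reg}
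\end{gather}
The substantive restriction is \eqref{curv}, which limits how fast the spectrum can fall away from frequency zero. The constant $K\ge3$ is fixed, and enters neither our tests nor our bounds. For $m=1$ and $\tau=\sqrt{\bar\rho}/(1-\bar\rho)$, the model contains all AR(1) processes with $0\le\rho\le\bar\rho$. We allow $\tau$ to depend on $n$ and put
\[
N=n/\tau,\qquad \eps=N^{-2/3}.
\]

\begin{assumption}\label{ass}
The numbers $m,k,p$ are fixed, $\tau$ is bounded away from zero, and $N\to\infty$. Furthermore, $\sqrt n\sum_{t=0}^n|x_{t+1}-x_t|$ is bounded uniformly in $n$ and in the unit vectors $x\in\spn(X)$, where we set $x_0=x_{n+1}=0$.
\end{assumption}

The design condition holds for an intercept, for polynomial trends, and for breaks at fixed interior fractions of the sample.

A test is a measurable function $\varphi$ of $Y$ with values in $[0,1]$. Its size, $\size(\varphi)$, is the supremum of its rejection probability over all $\beta$ with $R\beta=r$ and all $F\in\mathfrak F(\tau,K)$.

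Fix a mean $\mu_0$ of $Y$ that satisfies the null hypothesis, and an orthonormal basis $x^{(1)},\dots,x^{(p)}$ of the span of $X(X'X)^{-1}R'$. Let $\theta=(\theta_1',\dots,\theta_p')'$ be uniformly distributed on the unit sphere of $\mathbb R^q$. We write $\Pow_\delta(\varphi,F)$ for the rejection probability at the mean
\[
\mu_0+\delta\sum_{l=1}^p x^{(l)}\theta_l'\Omega^{1/2},
\]
averaged over $\theta$. This is the power criterion of the two papers just cited. In particular, $\Pow_0$ is a null rejection probability.

Let $Z\in\mathbb R^q$ stack the vectors $(Y-\mu_0)'x^{(l)}$; it does not depend on the choice of $\mu_0$. The Wald statistic based on an estimator $\check\Omega$ is
\[
T(\check\Omega)=Z'(I_p\otimes\check\Omega^{-1})Z,
\]
and is set to zero if $\check\Omega$ is singular.

Let $G_\delta$ be the survival function and $g_\delta$ the density of the $\chi^2_q$ distribution with noncentrality $\delta^2$. Fix $0<\alpha<1$ and define $c$ by $G_0(c)=\alpha$. Then $G_\delta(c)$ is the limiting power of the oracle test that uses $T(\Omega)$. For $\delta>0$ the ratio $L=g_\delta/g_0$ is a power series with positive coefficients. We define the positive constants
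\[
a=c\,g_\delta(c),\qquad \lambda=c\,L'(c)/L(c).
\]
Size is always taken over the entire model. Power is evaluated at processes of the following kind.

\begin{definition}
A sequence $F_n$ is \emph{regular with curvature $\kappa$} if $F_n\in\mathfrak F(\zeta\tau,K/3)$ for some fixed $0<\zeta<1$, the eigenvalues of $\tilde F_n(\omega)$ are bounded away from zero uniformly in $n$ and $\omega$, and
\[
\lim_{t\downarrow0}\limsup_{n\to\infty}\sup_{0<\tau|\omega|\le t}
\left|\frac{1-m^{-1}\tr\tilde F_n(\omega)}{\tau^2\omega^2}-\kappa\right|=0 .
\]
\end{definition}

Necessarily $\kappa<1$. White noise is regular with $\kappa=0$. A fixed stable and invertible vector ARMA process is regular whenever $\tau$ and $K$ are fixed and large enough.

\section{Size and Power of Tests of a Fixed Number of Restrictions}\label{main}

\subsection{A preliminary look at the location model}

The following heuristic explains the construction. Suppose that we had $\nu$ independent $N(0,\Omega)$ vectors from the lowest frequencies. The usual Wald statistic is then Hotelling's, with $\nu-m+1$ denominator degrees of freedom. If $\Omega$ were known up to a scalar, the same vectors would supply $m\nu$ degrees of freedom.

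The shape of $\Omega$ is not known, but it need not be estimated accurately. Take $\Omega=I$, and suppose that we use the weight matrix $I+\Psi$ and then estimate the scale. To first order, the statistic is multiplied by
\[
1+\theta'\Psi\theta-m^{-1}\tr\Psi,
\]
where $\theta$ is the direction of $Z$. This factor has mean one for \emph{every} $\Psi$. A biased shape estimator therefore distorts size only through $\|\Psi\|^2$, and it can use far more frequencies than the scale estimator.

\subsection{The two-bandwidth test}

Let $\phi_j$ be the unit vector with coordinates $\sqrt{2/n}\cos(\pi j(t-1/2)/n)$, and let $\psi_j$ be its projection on $\spn(X)^\perp$. Then $z_j=Y'\psi_j\in\mathbb R^m$ is the $j$-th cosine transform of the least squares residuals. Given a narrow bandwidth $B$ and a wide bandwidth $J$, define
\[
\hat\Omega_B=\sum_{\sqrt B<j\le B}w_jz_jz_j',\qquad
\Xi_1=\frac1J\sum_{J<j\le2J}z_jz_j',\qquad
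\Xi_2=\frac1J\sum_{2J<j\le3J}z_jz_j' .
\]
Here the $w_j$ are proportional to $1-j^2/B^2$ and sum to one. These are the quadratic spectral weights; omitting $j\le\sqrt B$ merely avoids a degrees of freedom correction for the regressors. The \emph{two-bandwidth estimator} is
\[
\tilde\Omega_B=\frac{\tr(\Xi_1^{-1}\hat\Omega_B)}{m}\;\Xi_1 .
\]
It is nonnegative definite and equivariant under linear transformations of the $m$ series. For $m=1$ it equals $\hat\Omega_B$. Except in Section \ref{many} we take $J=\lfloor N^{9/11}\rfloor$. The critical values are
\[
C(B,\kappa)=c\left(1+\frac{\kappa\pi^2B^2}{5N^2}+\frac{3(c+2-q)}{5mB}\right).
\]
To choose $B$ from the data, fix $\delta>0$ and set
\[
\hat\kappa=\frac{N^2}{4\pi^2J^2}\left(1-\frac{\tr(\Xi_1^{-1}\Xi_2)}m\right),\qquad
\hat B=\left(\frac{3\lambda N^2}{\pi^2m\hat\gamma}\right)^{1/3},
\]
where $\hat\gamma$ is the point of $[1/\log N,\log N]$ closest to $1-\hat\kappa$. The test $\varphi_n^*$ rejects if
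\[
T(\tilde\Omega_{\hat B})\ge C(\hat B,1)+cN^{-0.68}.
\]
The last term is a safety margin of smaller order than $\eps$.

\subsection{The power envelope and the size-power frontier}

Define
\[
\ell_n(\delta,\kappa)=\frac35\,a\,(1-\kappa)^{1/3}\left(\frac{3\pi\lambda\tau}{mn}\right)^{2/3}.
\]

\begin{theorem}\label{envelope}
Suppose Assumption \ref{ass} holds and fix $\delta>0$. Then the following holds:
\begin{enumerate}
\item For every sequence of tests with $\size(\varphi_n)\le\alpha$, and every regular sequence $F_n$ with curvature $\kappa$,
\[
\Pow_\delta(\varphi_n,F_n)\le G_\delta(c)-\ell_n(\delta,\kappa)+o(\eps).
\]
\item We have $\size(\varphi_n^*)\le\alpha$ for all sufficiently large $n$. For every regular sequence $F_n$ with curvature $\kappa$,
\[
\Pow_\delta(\varphi_n^*,F_n)=G_\delta(c)-\ell_n(\delta,\kappa)+o(\eps).
\]
\end{enumerate}
\end{theorem}

The tests in Part 1 may be randomized, need not be invariant, and may be designed for the particular $F_n$ at which power is evaluated. The test $\varphi_n^*$ does not depend on $F_n$.

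\begin{example}
\emph{(Testing a mean)} Let $m=p=1$, $\alpha=0.05$ and $\delta=2$. Then $\ell_n(\delta,0)\approx1.64\,(\tau/n)^{2/3}$. This is the price, under white noise, of guarding against persistence $\tau$. It is the same for a test on a trend slope or on a change in mean at a known date.
\end{example}

The next theorem allows for size distortion. A test is calibrated to reject with probability $\alpha$ at $F_n$, and we trade its worst-case overrejection $\Delta_S$ against its power loss $\Delta_P$.

\begin{theorem}\label{frontier}
Suppose Assumption \ref{ass} holds, and let $F_n$ be regular with curvature $\kappa$. Let $\Delta_S=s\eps$ for a fixed $s>0$, and define $\Delta_P=\Delta_P(\delta)$ by
\begin{equation}\label{front}
\Delta_P\sqrt{\Delta_S}=\frac{6\pi}{5^{3/2}}\,a\lambda\sqrt{(1-\kappa)\,c\,g_0(c)}\;\frac{\tau}{mn}.
\end{equation}
Then the following holds:
\begin{enumerate}
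\item If $\Pow_0(\varphi_n,F_n)=\alpha+o(\eps)$ and $\size(\varphi_n)\le\alpha+\Delta_S+o(\eps)$, then for every $\delta>0$
\[
\Pow_\delta(\varphi_n,F_n)\le G_\delta(c)-\Delta_P+o(\eps).
\]
\item Define $B$ by $\Delta_S=(1-\kappa)\,c\,g_0(c)\,\pi^2B^2/(5N^2)$. The test that rejects if $T(\tilde\Omega_B)\ge C(B,\kappa)$ satisfies the conditions of Part 1, and attains its bound simultaneously for all $\delta>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Take the location model and $\kappa=0$. The frontier of Lazarus, Lewis and Stock (2021), with their curvature parameter set to $2\tau^2$, is \eqref{front} \emph{without the factor $1/m$}. Thus, in the range where $\Delta_S$ and $\Delta_P$ are of the same order, their frontier holds for all tests if and only if $m=1$. At a given size distortion the power loss can be divided by $m$. At a given power loss the size distortion can be divided by $m^2$.
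\end{remark}

\subsection{Conventional Wald tests}

A \emph{quadratic Wald test} rejects if $T(\hat U'A\hat U)\ge C$. Here $\hat U$ is the matrix of residuals, $A$ is a nonrandom nonnegative definite $n\times n$ matrix, and $C>0$ is nonrandom. In the location model this covers the Bartlett, Parzen and quadratic spectral estimators with any nonrandom bandwidth, as well as series and batch means estimators.

\begin{theorem}\label{wald}
Suppose Assumption \ref{ass} holds, fix $\delta>0$, and put $\vartheta=m(m+p+1)/(mp+2)$. Every sequence of quadratic Wald tests with $\size(\varphi_n)\le\alpha$ satisfies, under white noise $F\equiv I$,
\[
\Pow_\delta(\varphi_n,I)\le G_\delta(c)-\vartheta^{2/3}\ell_n(\delta,0)+o(\eps).
\]
\end{theorem}

We have $\vartheta>1$ whenever $m>1$, and $\vartheta=m$ in the location model.

\subsection{Some discussion}

\textbf{A.} The optimal $\hat B$ \emph{increases} with the estimated persistence $\hat\kappa$, in contrast to the usual plug-in rules. The critical value has to allow for the largest bias in the model, whatever the data suggest. If the process is in fact persistent, little of this allowance is wasted, so that a wide band is cheap.

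\textbf{B.} Power in this section is averaged over directions. For $p=1$ and white noise, invariance makes the power of our tests the same in all directions. If the series differ in persistence, the bias of $\Xi_1$ moves power from some directions to others, by an amount that can be of larger order than $\eps$. We claim no optimality for individual directions.

\textbf{C.} The upper bounds on power remain valid in any larger model, including non-Gaussian ones. Attainment is proved only for Gaussian errors, and $\varphi_n^*$ is tuned to one value of $\delta$. The expansions are uniform over the covariance model, but they are asymptotic, and we have not examined their accuracy in small samples. The value of $\tau$ must be supplied by the user.

\section{Size and Power of Tests of Many Restrictions}\label{many}

We now consider the location model with $m\to\infty$. As before, $K$ is fixed and $\tau$ is bounded away from zero. We take $\delta^2=d\sqrt{2m}$ for a fixed $d>0$. The power of the oracle then tends to $\Phi(d-\Phi^{-1}(1-\alpha))$, where $\Phi$ is the standard normal distribution function.

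\begin{theorem}\label{highdim}
Suppose $m\to\infty$ and $N/m\to\infty$. Then the following holds:
\begin{enumerate}
\item Let $J=\lfloor\sqrt{mN}\rfloor$ and $B=(N/m)^{1/3}$. There are critical values
\[
C_n=m+(\Phi^{-1}(1-\alpha)+o(1))\sqrt{2m}
\]
such that the test rejecting if $T(\tilde\Omega_B)\ge C_n$ has size at most $\alpha$ for all large $n$. Its power tends to $\Phi(d-\Phi^{-1}(1-\alpha))$, uniformly over $F\in\mathfrak F(\tau,K)$ and over all directions $\theta$.
\item If in addition $N=o(m^{5/4})$, then every sequence of quadratic Wald tests with $\size(\varphi_n)\le\alpha$ satisfies $\limsup_n\Pow_\delta(\varphi_n,I)\le\alpha$.
\end{enumerate}
\end{theorem}

In the range of Part 2, the choice between size distortion and lack of power is thus forced by the form of the conventional statistic. The testing problem itself does not force it.

\section{General Principles Underlying the Size and Power Results}\label{general}

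The first principle applies to every test. It rests on a perturbation of the spectrum that raises the long-run covariance by the factor $1+\eta$ and is hard to detect. For $\gamma,\eta>0$ define
\begin{equation}\label{bump}
h(\omega)=(\eta-\gamma\tau^2\omega^2)_+,\qquad B_h=N\sqrt{\eta/\gamma}/\pi .
\end{equation}

\begin{proposition}\label{lower}
Suppose Assumption \ref{ass} holds and $F_n$ is regular with curvature $\kappa$. Fix $\delta>0$, $t>0$ and $0<\gamma<1-\kappa$, and let $\eta$ be a fixed positive multiple of $\eps$. Then, uniformly over all tests $\varphi$,
\begin{align*}
\Pow_\delta(\varphi,F_n)\le{}& G_\delta(c)+L(c)\big[(1-t)\Pow_0(\varphi,F_n)+t\size(\varphi)-\alpha\big]\\
&-ta\eta+\frac{2t^2a\,mB_h\eta^2}{15\lambda}+o(\eps).
\end{align*}
\end{proposition}

The second principle is an expansion that is uniform over the covariance model and allows a data-dependent bandwidth. Write $\hat v(\omega)=\sum_tv_te^{-\iota t\omega}$, and set
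\[
\mathrm{bias}_F(B)=\sum_jw_j\frac1{2\pi}\int|\hat\psi_j|^2\,(1-m^{-1}\tr\tilde F).
\]
The symbol $\tilde O$ denotes a bound up to powers of $\log N$.

\begin{proposition}\label{expansion}
Suppose Assumption \ref{ass} holds and fix $\delta\ge0$. Let $B$ and $b$ be functions of $(z_j)_{J<j\le3J}$ that are invariant under nonsingular linear transformations of the $m$ series. Assume $N^{2/3}/\log N\le B\le N^{2/3}\log N$ and $|b|\le\eps\log^3N$, and let $\varphi$ reject if $T(\tilde\Omega_B)\ge c(1+b)$. Then the following holds:
\begin{enumerate}
\item Uniformly over $F\in\mathfrak F(\tau,K)$,
\[
\Pow_\delta(\varphi,F)=G_\delta(c)-c\,g_\delta(c)\,\E[b-\mathrm{bias}_F(B)]-c^2g_\delta'(c)\,\E\frac{6}{5mB}+\tilde O(N^{-23/33}).
\]
\item Uniformly over these $F$ and $B$, $\mathrm{bias}_F(B)\le\pi^2B^2/(5N^2)+\tilde O(N^{-5/6})$.
\item If $F_n$ is regular with curvature $\kappa$, then $\mathrm{bias}_{F_n}(B)=(\kappa+o(1))\pi^2B^2/(5N^2)$ uniformly in $B$.
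\end{enumerate}
\end{proposition}

\appendix

\section{Appendix: Auxiliary Results}

The model and the power criterion are invariant under nonsingular linear transformations of the $m$ series, and so are the tests we construct. Hence we may take $\Omega=I$ whenever a single $F$ is considered. We write $\lesssim$ for an inequality up to a constant that depends on neither $n$ nor $F$.

We use two standard facts. First, if one of two Gaussian laws has a covariance matrix with eigenvalues bounded away from zero, their total variation distance is $\lesssim$ the distance between their means plus the Frobenius distance between their covariance matrices. Second, all $L^r$ norms, $1\le r<\infty$, are equivalent on polynomials of degree two in a Gaussian vector, and convergence in probability of such polynomials implies convergence in $L^2$. The constants in both facts are free of the dimension.

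Let $\Sigma$ be the covariance matrix of $(u_1',\dots,u_n')'$, and put $\mathcal E=\Sigma-I$. Define
\[
\varrho(\omega)=\min(\tau|\omega|,1),\qquad \|f\|_v^2=\frac1{2\pi}\int|\hat v|^2|f|^2 .
\]
We call $v\in\mathbb C^n$ \emph{localized at} $\omega_0\in[0,\pi/2]$ if $|\hat v(\omega)|\lesssim\sqrt n/(1+n\big||\omega|-\omega_0\big|)$.

\begin{lemma}\label{fourier}
Let $F\in\mathfrak F(\tau,K)$ with $\Omega=I$, let the design condition of Assumption \ref{ass} hold, and let $J=o(N)$. Then, with constants that do not depend on $m$:
\begin{enumerate}
\item $\|\mathcal E(v\otimes I_m)\|\le K\|\varrho\|_v$. For real $v$, $\big\|\Cov(U'v)-\|v\|^2I\big\|\le K\|\varrho\|_v^2$.
\item If $v$ is localized at $\omega_0$, then $\|\varrho-\varrho(\omega_0)\|_v^2\lesssim1/N$. Unit vectors in $\spn(X)$ are localized at $0$.
\item For $j\le3J$, $\|\phi_j-\psi_j\|\lesssim1/j$ and $\|\varrho-\pi j/N\|_{\psi_j}^2\lesssim1/N$. Hence $\|\varrho\|_{\psi_j}=\pi j/N+O(N^{-1/2})$.
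\item $\|\Cov(Z)-I\|\lesssim(\log N)/N$.
\item For $j_0\ge1$, the covariance matrix of $(z_j)_{j_0<j\le3J}$ is $I+O(1/j_0+\sqrt{J/N})$ in operator norm.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The matrix $\mathcal E$ is a compression of multiplication by $F-I$. Hence every array $y=(y_t)_{t\le n}$ of vectors in $\mathbb C^m$ satisfies
\begin{equation}\label{compress}
\|\mathcal Ey\|^2\le\frac{K^2}{2\pi}\int\varrho^2\|\hat y\|^2 .
\end{equation}
For real $v$ the function $|\hat v|^2$ is even, so only $\operatorname{Re}F$ contributes to $\Cov(U'v)$. By \eqref{reg}, $\|\operatorname{Re}F-I\|\le K\varrho^2$.

(2) We have $|\varrho(\omega)-\varrho(\omega_0)|\le\min(\tau\big||\omega|-\omega_0\big|,1)$ and $\int_{\mathbb R}\min(\tau^2t^2,1)/(nt^2)\,dt=4/N$. The second claim follows from $|\hat x|\le\sqrt n$ and summation by parts.

(3) The partial sums of $\phi_j$ are bounded by $\sqrt n/j$. Summation by parts gives $|\phi_j'x|\lesssim1/j$ for unit vectors $x\in\spn(X)$, which is the first claim. The vector $\phi_j$ is localized at $\pi j/n$. By (2), the remainder $\phi_j-\psi_j$ contributes $\lesssim j^{-1}(N^{-1/2}+j/N)$ to $\|\varrho-\pi j/N\|_{\psi_j}$.

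(4) The norm is $\lesssim\int n\varrho(\omega)(1+n|\omega|)^{-2}d\omega\lesssim(\log N)/N$.

(5) By (3), the Gram matrix of these $\psi_j$ is $I+O(1/j_0)$; it is also at most $I$. Let $y=\sum_j\psi_j\otimes y_j$ with $\sum\|y_j\|^2=1$. Write
\[
\varrho\hat y=\sum_j(\pi j/N)\hat\psi_jy_j+\sum_j(\varrho-\pi j/N)\hat\psi_jy_j .
\]
The $L^2$ norms of the two sums are $\lesssim J/N$ and $\lesssim N^{-1/2}\sum\|y_j\|\lesssim\sqrt{J/N}$. Now apply \eqref{compress}.
\end{proof}

\begin{lemma}\label{reduce}
Suppose Assumption \ref{ass} holds and $F\in\mathfrak F(\tau,K)$ has $\Omega=I$. Let $W$ stack vectors $U'v_i$, where the $v_i$ are orthogonal to $\spn(X)$ and have Gram matrix at most $I$. Assume $\Cov(W)\ge I/2$. Let $\check\Omega$ be a nonnegative definite function of $W$, and let $\varphi$ reject if $T(\check\Omega)\ge c$. Then
\[
\Pow_\delta(\varphi,F)=\E G_\delta(c\xi)+O(N^{-1}\log N),\qquad
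\xi=\big(\theta'(I_p\otimes\check\Omega^{-1})\theta\big)^{-1}.
\]
Here $\theta$ is uniform on the sphere and independent of $W$, and $\xi=\infty$ if $\check\Omega$ is singular.
\end{lemma}

\begin{proof}
By Lemma \ref{fourier}(1,2), $\|\Cov(Z,W)\|_F^2\lesssim1/N$. Given $W$, the noise in $Z$ therefore has a mean $\mu(W)$ with $\E\|\mu(W)\|^2\lesssim1/N$, and covariance matrix $I+O(N^{-1}\log N)$. Replacing this matrix by $I$ changes probabilities by $O(N^{-1}\log N)$.

The conditional rejection probability, averaged over the alternatives, is now an even function of $\mu$ with bounded second derivatives. Replacing $\mu$ by zero thus costs $O(1/N)$ in expectation. After these changes, $\|Z\|^2$ is noncentral $\chi^2_q$, the direction of $Z$ is uniform, and the length, the direction and $W$ are independent.
\end{proof}

\begin{lemma}\label{toeplitz}
Let $\mathsf T$ be the $n\times n$ Toeplitz matrix with entries $(2\pi)^{-1}\int e^{\iota(s-t)\omega}h(\omega)d\omega$, where $h$ is given by \eqref{bump} and $B_h\le n$. Then, for unit vectors $x\in\spn(X)$,
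\[
0\le\mathsf T\le\eta I,\qquad \tr\mathsf T\le\eta B_h,\qquad
\|\mathsf T\|_F^2\le\tfrac8{15}\eta^2B_h,\qquad
\|\mathsf Tx-\eta x\|^2\lesssim\eta^2/B_h .
\]
\end{lemma}

\begin{proof}
We have $h=\eta(1-\omega^2/\omega_h^2)_+$ with $\omega_h=\pi B_h/n$. The first three claims follow from $0\le h\le\eta$, $\tr\mathsf T=n(2\pi)^{-1}\int h$ and $\|\mathsf T\|_F^2\le n(2\pi)^{-1}\int h^2$. The last quantity is at most
\[
\frac1{2\pi}\int|\hat x|^2(\eta-h)^2\lesssim\eta^2\int_{\mathbb R}\frac{\min(\omega^2/\omega_h^2,1)}{n\omega^2}\,d\omega\lesssim\frac{\eta^2}{B_h}.\qedhere
\]
\end{proof}

\section{Appendix: Proofs for Section \ref{general}}

\textbf{Proof of Proposition \ref{lower}:} Take $F_n(0)=I$ and $\mu_0=0$. Put $F^*=F_n+hI$ and $d_n=1-m^{-1}\tr F_n$. Note that $B_h\eta$ is constant.

\emph{Step 1: $F^*\in\mathfrak F(\tau,K)$ for large $n$.} We have
\[
\tilde F^*-I=\frac{F_n-I-\min(\eta,\gamma\tau^2\omega^2)I}{1+\eta}.
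\]
For \eqref{curv} it suffices that $d_n+\min(\eta,\gamma\tau^2\omega^2)\le\tau^2\omega^2$. Since $\kappa<1-\gamma$, there is a $t_0>0$ such that this holds on $\tau|\omega|\le t_0$ for large $n$. For the other $\omega$ it holds as soon as $\eta\le(1-\zeta^2)t_0^2$. Condition \eqref{reg} follows from $\gamma\le1+K/3$, $K\ge3$, and $\min(\eta,\gamma\tau^2\omega^2)\le\varrho(\omega)$ for large $n$.

\emph{Step 2: a canonical form.} Let $\Sigma=I+\mathcal E$ belong to $F_n$. Then $\|\Sigma^{-1}\|\lesssim1$, and $F^*$ gives the covariance matrix $\Sigma+D$ with $D=\mathsf T\otimes I_m$. Premultiply the stacked data by $\Sigma^{-1/2}$. The two null laws become
\[
P_0=N(0,I),\qquad P_1=N(0,I+H),\qquad H=\Sigma^{-1/2}D\Sigma^{-1/2}.
\]
The alternative $Q$ becomes the mixture of the laws $N(\delta V_0\theta,I)$, where $V_0=\Sigma^{-1/2}\mathbf x$ and $\mathbf x=(x^{(1)},\dots,x^{(p)})\otimes I_m$.

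Clearly $\|H\|\lesssim\eta$. To bound $\|H\|_F$, let $e_\omega=(e^{\iota t\omega})_{t\le n}$, so that $\mathsf T=(2\pi)^{-1}\int h\,e_\omega e_\omega^*$. For $\omega$ in the support of $h$, the vector $e_\omega/\sqrt n$ is localized at $|\omega|$, and $\varrho(\omega)=o(1)$. Lemma \ref{fourier}(1,2) therefore gives
\[
\|\mathcal ED\|_F^2\le\eta\tr(\mathcal ED\mathcal E)
=\frac{\eta}{2\pi}\int h\,\|\mathcal E(e_\omega\otimes I_m)\|_F^2=o(\eta^2B_h).
\]
Now $\|H\|_F\le\|\Sigma^{-1}D\|_F\le\|D\|_F+\|\Sigma^{-1}\|\|\mathcal ED\|_F$. By Lemma \ref{toeplitz},
\begin{equation}\label{Hbound}
\|H\|_F^2\le\tfrac8{15}mB_h\eta^2+o(\eps)=O(\eps).
\end{equation}

Next, Lemma \ref{fourier} shows that
\[
V_0'V_0=I-\mathbf x'\mathcal E\mathbf x+\mathbf x'\mathcal E\Sigma^{-1}\mathcal E\mathbf x=I+O(N^{-1}\log N).
\]
Replacing $V_0$ by $V=V_0(V_0'V_0)^{-1/2}$ thus changes $Q$ by $o(\eps)$ in total variation. Furthermore, $\Sigma^{-1}\mathbf x=\mathbf x+o(1)$ and $D\mathbf x=\eta\mathbf x+o(\eta)$, so that $HV=\eta V+o(\eta)$. Let $H_\perp=(I-VV')H(I-VV')$. Replacing $H$ by $\eta VV'+H_\perp$ then changes $P_1$ by $o(\eps)$ in total variation. We make both replacements.

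Let $\chi$ be the squared length of $V'$ times the data. Under $P_0$ it is $\chi^2_q$-distributed, and
\[
\frac{dQ}{dP_0}=L(\chi),\qquad \frac{dP_1}{dP_0}=(1+S)(1+\eta M_\eta(\chi)).
\]
Here $M_\eta(\chi)\to(\chi-q)/2$ in $L^2$, and $1+S$ is the likelihood ratio belonging to $H_\perp$, which is independent of $\chi$. Expectations are now taken under $P_0$. If $h_i$ are the eigenvalues of $H_\perp$, then for $j=0,\dots,4$
\[
\E(1+S)^j=\prod_i(1+h_i)^{-(j-1)/2}(1-(j-1)h_i)^{-1/2}
=1+\tfrac14j(j-1)\|H_\perp\|_F^2+O(\eps^2).
\]
Hence $\E S=0$, $\E S^2\le\|H\|_F^2/2+O(\eps^2)$ and $\E S^4=O(\eps^2)$.

\emph{Step 3: the Neyman--Pearson bound.} Put $\Lambda=L(\chi)-L(c)(1+tS)$ and $M=tL(c)(1+S)M_\eta(\chi)$. Since $0\le\varphi\le1$,
\begin{equation}\label{NP}
\int\varphi\,dQ-L(c)\int\varphi\,d\big((1-t)P_0+tP_1\big)\le\E(\Lambda-\eta M)_+ .
\end{equation}
We have
\[
(\Lambda-\eta M)_+\le\Lambda_+-\eta M\mathbf 1\{\Lambda>0\}+\eta|M|\mathbf 1\{|\Lambda|\le\eta|M|\}.
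\]
The variable $M$ converges in $L^2$, and $\Lambda$ converges in probability to $L(\chi)-L(c)$, which has no atom. So the last term has expectation $o(\eta)$, and
\[
\E M\mathbf 1\{\Lambda>0\}\to tL(c)\,\E\big[\tfrac12(\chi-q)\mathbf 1\{\chi>c\}\big]=tL(c)\,c\,g_0(c)=ta .
\]
The function $f(y)=\E(L(\chi)-y)_+$ is Lipschitz on $\mathbb R$ and smooth near $L(c)$. It satisfies $f(L(c))=G_\delta(c)-L(c)\alpha$ and $f''(L(c))=g_0(c)/L'(c)$. Therefore $\E\Lambda_+=\E f(L(c)(1+tS))$ can be expanded with a remainder $\E S^2o_S$, where $o_S$ is bounded and tends to zero with $S$. This remainder is $o(\eps)$ by the Cauchy--Schwarz inequality. Since $L(c)^2g_0(c)/L'(c)=a/\lambda$, we obtain
\[
\E\Lambda_+=G_\delta(c)-L(c)\alpha+\frac{t^2a}{2\lambda}\E S^2+o(\eps).
\]
Insert these relations and \eqref{Hbound} into \eqref{NP}. By Step 1, $\int\varphi\,dP_1\le\size(\varphi)+o(\eps)$, and the result follows. $\blacksquare$

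\bigskip

\textbf{Proof of Proposition \ref{expansion}:} Take $\Omega=I$, and let $B_-$ and $B_+$ be the bounds on $B$. The weights satisfy
\[
w_j\lesssim\frac1B,\qquad
\sum w_j^2=\frac6{5B}(1+O(B^{-1/2})),\qquad
\sum w_jj^2=\frac{B^2}5(1+O(B^{-1/2})).
\]

(2) By \eqref{curv} and $F\ge0$ we have $1-m^{-1}\tr F\le\varrho^2$. By Lemma \ref{fourier}(3),
\[
\sum_jw_j\|\varrho\|_{\psi_j}^2=\pi^2B^2/(5N^2)+\tilde O(N^{-5/6}).
\]

(3) Fix $t>0$. There is a $t_0>0$ such that $|1-m^{-1}\tr F_n-\kappa\varrho^2|\le t\varrho^2$ on $\{\varrho\le t_0\}$ for large $n$. Elsewhere the left-hand side is $\lesssim\varrho^2\le4(\varrho-\pi j/N)^2$ for $j\le3J$ and large $n$. Hence, uniformly in $j\le3J$,
\begin{equation}\label{local}
\frac1{2\pi}\int|\hat\psi_j|^2(1-m^{-1}\tr F_n)=(\kappa+o(1))\frac{\pi^2j^2}{N^2}+O(jN^{-3/2}+N^{-1}).
\end{equation}
Summing with the weights $w_j$ proves the claim.

(1) \emph{Step 1: the two bands are almost independent.} Let $\mathcal P=(z_i)_{J<i\le3J}$, and put $\mu_j=\E(z_j\mid\mathcal P)$ for $j\le B_+$. We claim that
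\begin{equation}\label{muj}
\E\|\mu_j\|^2=\tilde O(1/J).
\end{equation}
By Lemma \ref{fourier}(5), the left-hand side is $\lesssim\sum_{J<i\le3J}\|\Cov(z_j,z_i)\|_F^2$, and
\[
\Cov(z_j,z_i)=(\psi_j'\psi_i)I+\frac1{2\pi}\int\overline{\hat\psi_j}\,\hat\psi_i\,(F-I).
\]
The first term is $\lesssim1/(ij)$ and contributes $O(1/J)$ to the sum. Split the integral at $|\omega|=2\pi B_+/n$.

In the outer region, $\|F-I\|\le2K|\varrho-\pi j/N|$. The $\psi_i$ have Gram matrix at most $I$, so Bessel's inequality and Lemma \ref{fourier}(3) bound the contribution of this region by $O(1/N)$.

In the inner region, $|\hat\psi_i|\lesssim\sqrt n/i$ and $\|F-I\|\lesssim B_+/N$, and the integral of $|\hat\psi_j|$ is $\lesssim\sqrt{B_+/n}$. This region contributes $\lesssim\sum_iB_+^3/(iN)^2=\tilde O(1/J)$. This proves \eqref{muj}.

\emph{Step 2: moments.} Put $\Delta=\hat\Omega_B-I$ and $\bar\Delta=m^{-1}\tr\Delta$. Given $\mathcal P$, the weights are fixed. The vectors $z_j$, $\sqrt{B_-}<j\le B_+$, are conditionally Gaussian with means $\mu_j$. By Lemma \ref{fourier}(5), their joint conditional covariance matrix is $I+O(N^{-1/11})$. Moreover,
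\[
\E(\Delta\mid\mathcal P)=\sum_jw_j(\Cov(z_j)-I)+\sum_jw_j(\mu_j\mu_j'-\E\mu_j\mu_j').
\]
The first sum is $\tilde O(\eps)$ by Lemma \ref{fourier}(1,3) and $\|\psi_j\|^2=1-O(j^{-2})$. Its trace divided by $m$ equals $-\mathrm{bias}_F(B)+O(B^{-3/2})$. By \eqref{muj}, the second sum is $\tilde O(1/J)$ in every $L^r$. The conditional variance of $\bar\Delta$ is
\[
\frac2m\sum_jw_j^2\,(1+O(N^{-1/11}))+O\Big(B^{-1}\sum_jw_j\|\mu_j\|^2\Big),
\]
and those of the entries of $\Delta$ are of the same order. Consequently $\E\|\Delta\|^r=\tilde O(N^{-r/3})$ for every $r\ge1$, and
\begin{equation}\label{moments}
\E\bar\Delta=-\E\,\mathrm{bias}_F(B)+\tilde O(N^{-9/11}),\qquad
\E\bar\Delta^2=\E\frac{12}{5mB}+\tilde O(N^{-25/33}).
\end{equation}
By the same lemma, the matrices $\Xi_i$ have bias $O(J^2/N^2)$ and variance $O(1/J)$. Hence
\begin{equation}\label{Xi}
\E\|\Xi_i-I\|^2\lesssim N^{-8/11},\qquad i=1,2 .
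\end{equation}

\emph{Step 3: expansion.} Apply Lemma \ref{reduce} with $W=(z_j)_{\sqrt{B_-}<j\le3J}$ and $\check\Omega=(1+b)\tilde\Omega_B$. By \eqref{Xi}, the event $\mathcal G=\{\|\Xi_1-I\|\le1/2\}$ fails with probability $O(N^{-8/11})$. On $\mathcal G$ write $\Xi_1^{-1}=I+\Psi$, so that $\|\Psi\|\le2\|\Xi_1-I\|\le1$. There,
\begin{align*}
\xi&=(1+b)\frac{m^{-1}\tr\big((I+\Psi)(I+\Delta)\big)}{1+\theta'(I_p\otimes\Psi)\theta}\\
&=1+b+\bar\Delta+\big[m^{-1}\tr\Psi-\theta'(I_p\otimes\Psi)\theta\big]
+O\big((\|\Psi\|+|b|)(\|\Psi\|+\|\Delta\|)\big).
\end{align*}
The term in brackets has mean zero with respect to $\theta$. By the Cauchy--Schwarz inequality, both $\E\|\Psi\|\|\Delta\|\mathbf 1_{\mathcal G}$ and $\E\|\Delta\|\mathbf 1_{\mathcal G^c}$ are $\tilde O(N^{-4/11-1/3})=\tilde O(N^{-23/33})$. Up to errors of this order, therefore,
\[
\E(\xi-1)\mathbf 1_{\mathcal G}=\E(b+\bar\Delta),\qquad
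\E(\xi-1)^2\mathbf 1_{\mathcal G}=\E\bar\Delta^2,\qquad
\E|\xi-1|^3\mathbf 1_{\mathcal G}=0 .
\]
Since $G_\delta$ is bounded, and smooth near $c$,
\begin{equation}\label{taylor}
G_\delta(c\xi)=G_\delta(c)-c\,g_\delta(c)(\xi-1)-\tfrac12c^2g_\delta'(c)(\xi-1)^2+O(|\xi-1|^3).
\end{equation}
Taking expectations and using \eqref{moments} completes the proof. $\blacksquare$

\section{Appendix: Proofs for Section \ref{main}}

We have $cg_0'(c)/g_0(c)=(q-2-c)/2$ and $cg_\delta'(c)/g_\delta(c)=(q-2-c)/2+\lambda$. Suppose that $b=b_0+3(c+2-q)/(5mB)$ in Proposition \ref{expansion}. Its first part then reads
\begin{align}
\Pow_0(\varphi,F)&=\alpha-c\,g_0(c)\,\E[b_0-\mathrm{bias}_F(B)]+\tilde O(N^{-23/33}),\label{null}\\
\Pow_\delta(\varphi,F)&=G_\delta(c)-a\,\E\Big[b_0-\mathrm{bias}_F(B)+\frac{6\lambda}{5mB}\Big]+\tilde O(N^{-23/33}).\label{alt}
\end{align}

\textbf{Proof of Theorem \ref{envelope}:} (1) Apply Proposition \ref{lower} with $t=1$ and $\eta=\gamma^{1/3}(3\pi\lambda/(mN))^{2/3}$. Then $mB_h\eta=3\lambda$, and the bound becomes $G_\delta(c)-\frac35a\eta+o(\eps)$. Now let $\gamma\uparrow1-\kappa$.

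(2) For $\varphi_n^*$ we have $b_0=\pi^2\hat B^2/(5N^2)+N^{-0.68}$. Since $0.68<23/33$, equation \eqref{null} and Proposition \ref{expansion}(2) show that $\Pow_0(\varphi_n^*,F)\le\alpha$ for all $F\in\mathfrak F(\tau,K)$, once $n$ is large. The null rejection probability does not depend on $\mu_0$. Hence the size is at most $\alpha$.

Let $F_n$ be regular. By \eqref{local}, $m^{-1}\tr(\Xi_1-\Xi_2)$ has mean $(4\pi^2\kappa+o(1))J^2/N^2$, and its variance is $O(1/J)$. On $\mathcal G$, it differs from $1-m^{-1}\tr(\Xi_1^{-1}\Xi_2)$ by $O(\|\Xi_1-I\|^2+\|\Xi_2-I\|^2)$. As $J^2/N^2$ is of order $N^{-4/11}$, Chebyshev's inequality and \eqref{Xi} give
\[
\Pr(|\hat\kappa-\kappa|>t)=O(N^{-1/11})\qquad\text{for every fixed }t>0 .
\]
The ratio $\hat B/N^{2/3}$ and its reciprocal are bounded by $\log N$. So, with an error $o(\eps)$, we may replace $\hat B$ in \eqref{alt} by $B=(3\lambda N^2/(\pi^2m(1-\kappa)))^{1/3}$. By Proposition \ref{expansion}(3), the power loss is
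\[
a\Big(\frac{(1-\kappa)\pi^2B^2}{5N^2}+\frac{6\lambda}{5mB}\Big)+o(\eps)=\frac{9a\lambda}{5mB}+o(\eps)=\ell_n(\delta,\kappa)+o(\eps).\quad\blacksquare
\]

\textbf{Proof of Theorem \ref{frontier}:} (1) Apply Proposition \ref{lower} with $\eta=5\Delta_S/(c\,g_0(c))$ and the constant $t=3\lambda/(mB_h\eta)$. Since $L(c)\Delta_S=a\eta/5$, the power loss is at least
\[
\frac45ta\eta-\frac25ta\eta+o(\eps)=\frac{6a\lambda}{5mB_h}+o(\eps).
\]
Inserting $B_h$ and letting $\gamma\uparrow1-\kappa$ gives \eqref{front}.

(2) Here $b_0=\kappa\pi^2B^2/(5N^2)$. Both conditions follow from \eqref{null} and Proposition \ref{expansion}(2,3). By \eqref{alt}, the power loss is $6a\lambda/(5mB)+o(\eps)=\Delta_P+o(\eps)$. $\blacksquare$

\bigskip

\textbf{Proof of Theorem \ref{wald}:} We may assume $AX=0$ and $\tr A=1$. Write $\hat\Omega=U'AU$ and $\sigma=\|A\|_F$. It suffices to consider subsequences along which the power tends to $G_\delta(c)$.

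Under white noise, the null rejection probability and the power are exactly $\E G_0(C\xi)$ and $\E G_\delta(C\xi)$, with $\xi$ formed from $\hat\Omega$. The function $G_\delta-L(c)G_0$ has its unique maximum on $[0,\infty]$ at $c$. Hence $C\xi\to c$ in probability. For quadratic forms on the sphere of $\mathbb R^q$, convergence in measure implies convergence in norm. So $C\hat\Omega\to cI$ in probability, and thus in $L^2$. It follows that $C=c(1+b)$ with $b\to0$, and that $\sigma\to0$.

Take $\gamma=1$ and $\eta=(3\pi\vartheta\lambda/(mN))^{2/3}$ in \eqref{bump}. Then $F^*=(1+h)I/(1+\eta)$ belongs to $\mathfrak F(\tau,K)$. Lemma \ref{reduce} applies under $F^*$, with the $v_i$ an orthonormal basis of $\spn(X)^\perp$. Put $\Delta=(1+b)\hat\Omega-I$ and $M=I_p\otimes\Delta$. If $\|\Delta\|\le1/2$, the variable $\xi$ formed from $I+\Delta$ satisfies
\[
\xi=1+\theta'M\theta+(\theta'M\theta)^2-\theta'M^2\theta+O(\|\Delta\|^3).
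\]
Until the end of the proof, equalities hold up to $o(|b|+\sigma^2+\eps)$. Under both $I$ and $F^*$, the term $\E\|\Delta\|^3$ is negligible, $\E\tr\Delta^2=m(m+1)\sigma^2$ and $\E(\tr\Delta)^2=2m\sigma^2$. Hence
\[
v:=\E(\theta'M\theta)^2=\frac{2p\,\E\tr\Delta^2+p^2\,\E(\tr\Delta)^2}{q(q+2)}=\frac{2\vartheta\sigma^2}m .
\]
The mean of $\theta'M\theta$ is $b$ under $I$, and $b-\eta+\tr(A\mathsf T)$ under $F^*$. Set $b_0=b+v-(m+1)\sigma^2+(q-2-c)v/4$. Then \eqref{taylor} gives
\begin{align*}
\Pow_0(\varphi_n,F^*)&=\alpha-c\,g_0(c)\big(b_0-\eta+\tr(A\mathsf T)\big),\\
\Pow_\delta(\varphi_n,I)&=G_\delta(c)-a\big(b_0+\vartheta\lambda\sigma^2/m\big).
\end{align*}
Since $b=b_0+O(\sigma^2)$, the error terms amount to a factor $1+o(1)$ on $b_0$ and an additive $o(\sigma^2+\eps)$. Also $0\le\tr(A\mathsf T)\le\min(\eta,\sigma\|\mathsf T\|_F)$. The size constraint therefore shows that the power loss divided by $a$ is at least
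\[
\eta-\sigma\|\mathsf T\|_F+(1-o(1))\frac{\vartheta\lambda\sigma^2}m-o(\eps)
\ge\eta-\frac{m\|\mathsf T\|_F^2}{4\vartheta\lambda}-o(\eps)\ge\frac35\eta-o(\eps).
\]
The last step uses Lemma \ref{toeplitz} and $mB_h\eta=3\vartheta\lambda$. $\blacksquare$

\section{Appendix: Proofs for Section \ref{many}}

We use the following case of Theorem 8 in Carbery and Wright (2001). If $P$ is a nonzero polynomial of degree at most two in a standard Gaussian vector, then $\Pr(|P|\le t\|P\|_{L^2})\lesssim\sqrt t$, with an absolute constant.

\bigskip

\textbf{Proof of Theorem \ref{highdim}:} (1) Take $\Omega=I$ and allow $d\ge0$. Here $\psi_j=\phi_j$. All estimates below are uniform in $F$ and $\theta$.

Consider the covariance matrix of $Z$, $(z_j)_{j\le B}$ and $(z_j)_{J<j\le2J}$. Replace the rows and columns of the first two groups by those of the identity matrix. By Lemma \ref{fourier}(1--3), the squared Frobenius norm of the change is
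\[
\lesssim m(B^3/N^2+B/N)\to0 .
\]
By Lemma \ref{fourier}(5), the last group has covariance matrix $I+o(1)$. Hence, up to $o(1)$ in total variation, $Z-\delta\theta$ and the $z_j$, $j\le B$, are independent standard normal vectors that are independent of $\Xi_1$.

For each unit vector $y$, the variable $y'\Xi_1y$ lies between $(1\pm o(1))\chi^2_J/J$. Take a $1/4$-net of the sphere with at most $9^m$ points. Since $m/J\to0$, the exponential tail bound for $\chi_J^2$ shows that $\Psi=\Xi_1^{-1}-I$ satisfies $\|\Psi\|=o_p(1)$. Computing means and variances given $\Psi$, and using $\delta^2=O(\sqrt m)$, we find
\[
Z'\Xi_1^{-1}Z=\|Z\|^2+\tr\Psi+o_p(\sqrt m),\qquad
\tr(\Xi_1^{-1}\hat\Omega_B)=m+\tr\Psi+O_p(\sqrt{m/B}).
\]
The statistic is $m$ times the ratio of these quantities. As $\tr\Psi=o_p(m)$, it equals $\|Z\|^2+o_p(\sqrt m)$. Therefore $(T(\tilde\Omega_B)-m)/\sqrt{2m}$ converges in distribution to $N(d,1)$, uniformly. The case $d=0$ yields the critical values, and the case $d>0$ yields the power.

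(2) Take $\gamma=1$ and $\eta=l_n/\sqrt m$ in \eqref{bump}. Let $l_n\to\infty$ so slowly that $l_n\le\log m$ and $B_h=o(m)$; this is possible because $N=o(m^{5/4})$. Eventually $B_h\ge m^{3/4}$. The spectrum $F^*=(1+h)I$ belongs to $\mathfrak F(\tau,K)$, and under it the columns of $U$ are independent $N(0,I+\mathsf T)$.

Let $x=n^{-1/2}(1,\dots,1)'$, and replace $\mathsf T$ by $\eta xx'+(I-xx')\mathsf T(I-xx')$. By Lemma \ref{toeplitz}, this changes the law of $U$ by $\lesssim(m\eta^2/B_h)^{1/2}\to0$ in total variation. Afterwards $Z$ is $N(0,(1+\eta)I)$ and independent of the residuals.

We may assume that $Ax=0$ and that $A$ has rank at least $m$, since otherwise the test never rejects. Let $a_i$ be the ordered positive eigenvalues of $A$. Those of $A^{1/2}(I+\mathsf T)A^{1/2}$ are $a_i(1+\eta_i)$ with $0\le\eta_i\le\eta$. Taking determinants on the range of $A$ gives $\sum\log(1+\eta_i)\le\tr\mathsf T\le\eta B_h$. Hence $\sum\eta_i^2\le2\eta^2B_h$.

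Let $\mathsf G$ be a standard Gaussian matrix with $m$ columns, and define
\[
Q_0=\min_{y:\,y_1=1}\sum_ia_i(\mathsf Gy)_i^2,\qquad
Q_1=\min_{y:\,y_1=1}\sum_ia_i(1+\eta_i)(\mathsf Gy)_i^2 .
\]
By rotation invariance, the statistic is distributed as $T_{\rm alt}=\chi_{\rm alt}/Q_0$ under the white noise alternative. Under the modified null law it is distributed as $T_{\rm null}=(1+\eta)\chi_{\rm null}/Q_1$. Here $\chi_{\rm alt}$ and $\chi_{\rm null}$ are independent of $\mathsf G$, and both equal $m(1+O_p(m^{-1/2}))$. It suffices to show that
\[
\Pr(T_{\rm alt}\ge C>T_{\rm null})\to0 .
\]

Let $e_i=\sqrt{a_i}(\mathsf Gy)_i$ at the minimizer for $Q_0$. Then $Q_0=\|e\|^2$ and $Q_1\le Q_0+\sum\eta_ie_i^2$. Condition on the last $m-1$ columns of $\mathsf G$. The vector $e$ is the residual of a regression on these weighted columns, so it is $N(0,\Gamma)$ for some $\Gamma\ne0$. Put $s=\|\Gamma\|_F/\tr\Gamma$ and $s_n=(mB_h)^{-1/4}$. Note that $m^{-1/2}\ll s_n\ll B_h^{-1/2}$.

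On $\{s\le s_n\}$ we have $Q_0=(1+o_p(1))\tr\Gamma$. The conditional mean of $\sum\eta_ie_i^2$ is at most $\eta\sqrt{2B_h}\,\|\Gamma\|_F=o(\eta)\tr\Gamma$. Hence $Q_1\le(1+o_p(\eta))Q_0$. Since $\eta\gg m^{-1/2}$, the probability that $s\le s_n$ and $T_{\rm null}<T_{\rm alt}$ tends to zero.

On $\{s>s_n\}$ we use $Q_1\le(1+\eta)Q_0$. The event in question then implies $\chi_{\rm null}<CQ_0\le\chi_{\rm alt}$. Choose $t_n$ with $m^{-1/2}\ll t_n\ll s_n$, and put $y_n=m/C$. Outside an event of vanishing probability, it follows that $|Q_0-y_n|\le t_ny_n$. The conditional $L^2$ norm of $Q_0-y_n$ is at least $\max(|y_n-\tr\Gamma|,\|\Gamma\|_F)$, and hence at least $y_n/(1+1/s_n)$. By the Carbery--Wright inequality, the conditional probability of $|Q_0-y_n|\le t_ny_n$ is $\lesssim(t_n(1+1/s_n))^{1/2}\to0$. $\blacksquare$

\section*{References}
\begin{description}\small\itemsep0pt
\item Andrews, D. W. K. (1991). Heteroskedasticity and autocorrelation consistent covariance matrix estimation. \emph{Econometrica} 59, 817--858.
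\item Armstrong, T. B. and Koles\'ar, M. (2018). Optimal inference in a class of regression models. \emph{Econometrica} 86, 655--683.
\item Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. \emph{Mathematical Research Letters} 8, 233--248.
\item Donoho, D. L. (1994). Statistical estimation and optimal recovery. \emph{Annals of Statistics} 22, 238--270.
\item Dou, L. (2024). Optimal HAR inference. \emph{Quantitative Economics} 15, 1107--1149.
\item Kiefer, N. M. and Vogelsang, T. J. (2005). A new asymptotic theory for heteroskedasticity-autocorrelation robust tests. \emph{Econometric Theory} 21, 1130--1164.
\item Lazarus, E., Lewis, D. J. and Stock, J. H. (2021). The size-power tradeoff in HAR inference. \emph{Econometrica} 89, 2497--2516.
\item M\"uller, U. K. (2007). A theory of robust long-run variance estimation. \emph{Journal of Econometrics} 141, 1331--1352.
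\item M\"uller, U. K. (2014). HAC corrections for strongly autocorrelated time series. \emph{Journal of Business and Economic Statistics} 32, 311--322.
\item M\"uller, U. K. and Watson, M. W. (2022). Spatial correlation robust inference. \emph{Econometrica} 90, 2901--2935.
\item Newey, W. K. and West, K. D. (1987). A simple, positive semi-definite, heteroskedasticity and autocorrelation consistent covariance matrix. \emph{Econometrica} 55, 703--708.
\item P\"otscher, B. M. and Preinerstorfer, D. (2018). Controlling the size of autocorrelation robust tests. \emph{Journal of Econometrics} 207, 406--431.
\item P\"otscher, B. M. and Preinerstorfer, D. (2019). Further results on size and power of heteroskedasticity and autocorrelation robust tests, with an application to trend testing. \emph{Electronic Journal of Statistics} 13, 3893--3942.
\item Preinerstorfer, D. and P\"otscher, B. M. (2016). On size and power of heteroskedasticity and autocorrelation robust tests. \emph{Econometric Theory} 32, 261--358.
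\item Rao, J. N. K. and Scott, A. J. (1981). The analysis of categorical data from complex sample surveys: chi-squared tests for goodness of fit and independence in two-way tables. \emph{Journal of the American Statistical Association} 76, 221--230.
\item Sun, Y. (2014). Let's fix it: Fixed-$b$ asymptotics versus small-$b$ asymptotics in heteroskedasticity and autocorrelation robust inference. \emph{Journal of Econometrics} 178, 659--677.
\item Sun, Y., Phillips, P. C. B. and Jin, S. (2008). Optimal bandwidth selection in heteroskedasticity-autocorrelation robust testing. \emph{Econometrica} 76, 175--194.
\item Thomas, D. R. and Rao, J. N. K. (1987). Small-sample comparisons of level and power for simple goodness-of-fit statistics under cluster sampling. \emph{Journal of the American Statistical Association} 82, 630--636.
\item Velasco, C. and Robinson, P. M. (2001). Edgeworth expansions for spectral density estimates and studentized sample mean. \emph{Econometric Theory} 17, 497--539.
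\item Zhang, Y. and Shao, X. (2026). Another look at bandwidth-free inference: a sample splitting approach. arXiv:2606.00864.
\end{description}

\end{document}
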